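\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.2in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FP}{{\rm FP}}
\newcommand{\wX}{\widetilde{X}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{imain}{Theorem}
\renewcommand{\theimain}{\Alph{imain}}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title{Holomorphic one-forms and finiteness properties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $X$ be a compact K\"ahler manifold of dimension $n$. We prove that, in every degree and over every coefficient ring, the homological Bieri--Neumann--Strebel--Renz invariant of $X$ is the complement of finitely many rational sub-Hodge structures of $H^1(X,\R)$. In degree one this is a theorem of Delzant. When $X$ is aspherical, our result describes the coabelian subgroups of $\pi_1(X)$ of type $\FP_k$, and we show that the invariant of degree $n$ consists exactly of the real parts of holomorphic one-forms without zeros. In particular, Kotschick's conjecture holds for aspherical K\"ahler manifolds: such a manifold fibers over the circle if and only if it carries a nowhere vanishing holomorphic one-form. We also construct irrational pencils with nondegenerate critical points on ball quotients of every dimension. They yield projective subgroups of hyperbolic groups which are of type $\mathscr{F}_{n-1}$ but not of type $\mathscr{F}_n$.
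\end{abstract}

\section{Introduction}

\subsection{Finiteness properties and K\"ahler groups}

Let $R$ be a nonzero commutative ring. A group $N$ is of type $\FP_k(R)$ if the trivial $RN$-module $R$ has a projective resolution whose terms are finitely generated up to degree $k$. It is of type $\mathscr{F}_k$ if it has a classifying space with finite $k$-skeleton; this implies $\FP_k(R)$ for all $R$. Holomorphic maps are a rich source of groups which satisfy these conditions only up to a certain degree. This was discovered by Kapovich~\cite{Ka} and by Dimca, Papadima and Suciu~\cite{DPS}, who used it to answer a question of Koll\'ar~\cite{Ko}. By an \emph{irrational pencil} we mean a holomorphic map with connected fibers onto a closed Riemann surface of positive genus. Our starting point is the following result.

\begin{thm}[Dimca--Papadima--Suciu~\cite{DPS}, Nicol\'as--Py~\cite{NP}]\label{np}
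Consider an irrational pencil on a compact aspherical complex manifold of dimension $n\ge 2$, whose critical set is finite and nonempty. Let $N$ be the kernel of the induced map on fundamental groups. Then $N$ is of type $\mathscr{F}_{n-1}$ and $H_n(N,\Q)$ has infinite dimension. If $n\ge 3$, then $N$ is the fundamental group of a smooth fiber.
\end{thm}

Behind this statement lies a general problem. Given an aspherical compact K\"ahler manifold, which subgroups containing the commutator subgroup of its fundamental group are of type $\FP_k$, and how can one read this from the complex geometry? To treat it one has to replace pencils by arbitrary holomorphic one-forms. Their zeros need not be isolated, and their periods need not be discrete.

\medskip
\noindent{\bf Notations.} In the whole article $X$ is a connected compact K\"ahler manifold of dimension $n\ge1$, $G$ is its fundamental group and $p:\wX\to X$ is its universal cover. Homology has coefficients in $R$ unless we say otherwise. We write $W$ for the space of holomorphic one-forms on $X$, and we identify it with $H^1(X,\R)={\rm Hom}(G,\R)$ by the map $\alpha\mapsto[\re\alpha]$. A complex subspace of $W$ is called \emph{rational} if it is spanned over $\R$ by classes in $H^1(X,\Q)$. These subspaces are the rational sub-Hodge structures; equivalently, they are the pullbacks of $H^1(T,\R)$ for the quotient tori $T$ of the Albanese torus of $X$. For $\alpha\in W$ we denote by $Z(\alpha)$ its zero set and by $F:\wX\to\C$ a primitive of $p^*\alpha$, and we consider the half-spaces
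$$X^a=\{x\in\wX : \re F(x)<a\}\qquad (a\in\R).$$

The \emph{BNSR invariant} $\Sigma^k(X,R)$ is the set of those $\alpha\in W$ for which there is a $\lambda\ge0$ such that the map
\begin{equation}\label{defsigma}
H_i(\wX,X^{a})\to H_i(\wX,X^{a+\lambda})
\end{equation}
is zero for all $a\in\R$ and all $i\le k$. It does not contain $0$. Replacing $\re F$ by any continuous function at bounded distance from it gives the same condition. As a subset of $H^1(X,\R)$, the set $\Sigma^k(X,R)$ is a homotopy invariant, and it is the set of classes whose Novikov homology over $RG$ vanishes up to degree $k$; see~\cite{FGS}. If $X$ is aspherical it is, up to a sign convention, the cone over the invariant of the group $G$ defined in~\cite{BNS,BR}. In that case the theorem of Bieri and Renz~\cite[Theorem B]{BR} (see~\cite{Fi} for general rings) states:
\begin{equation}\label{br}
\begin{array}{c}
\text{a subgroup $N\supset[G,G]$ is of type $\FP_k(R)$ if and only if}\\
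\text{every nonzero character of $G$ vanishing on $N$ lies in $\Sigma^k(X,R)$.}
\end{array}
\end{equation}

For general groups these invariants are hard to compute, and they need not be stable under $\xi\mapsto-\xi$. For K\"ahler manifolds the first one is understood.

\begin{thm}[Delzant~\cite{De}]\label{delzant}
The complement of $\Sigma^1(X,\Z)$ is the union of $\{0\}$ and of the subspaces pulled back from the finitely many fibrations of $X$ onto hyperbolic $2$-orbifolds of positive genus.
\end{thm}

In higher degrees, Llosa Isenrich and Py~\cite{LP1} showed that a form with finitely many zeros on an aspherical $X$ lies in $\Sigma^{n-1}$. They deduced that hyperbolic groups have subgroups of type $\mathscr{F}_{n-1}$ but not $\mathscr{F}_n$ for all $n$. The purpose of this article is to describe $\Sigma^k(X,R)$ for all $k$, without any assumption on the zeros.

\subsection{One-forms and BNSR invariants}

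Let $\alpha\in W$ be nonzero. Near $Z(\alpha)$ it has a primitive $f$ which vanishes on $Z(\alpha)$. In Section~\ref{half} we define small open neighborhoods $O$ of $Z(\alpha)$, called \emph{boxes}, which play the role of Milnor balls. We set $O^-=O\cap\{\re f<0\}$. Let $(O_j)$ be the connected components of $p^{-1}(O)$, let $O_j^-=O_j\cap p^{-1}(O^-)$, and let $c_j$ be the constant value of $F-f\circ p$ on $O_j$. The \emph{vanishing homology} of $\alpha$ is
$$V_i(\alpha)=H_i\big(p^{-1}(O),p^{-1}(O^-)\big)=\bigoplus_j H_i(O_j,O_j^-).$$
Our first result says that these local contributions never cancel each other.

\begin{imain}\label{thA}
For all $a\in\R$ and all $i$ there is an isomorphism
$$H_i(\wX,X^a)\simeq\bigoplus_{\re c_j\ge a}H_i(O_j,O_j^-).$$
Moreover, $\alpha\in\Sigma^k(X,R)$ if and only if $V_i(\alpha)=0$ for all $i\le k$.
\end{imain}

In particular the vanishing of $V_i(\alpha)$ does not depend on the box. By letting $\alpha$ vary we obtain the following structure theorem.

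\begin{imain}\label{thB}
For every $k$ and every $R$, the complement of $\Sigma^k(X,R)$ in $H^1(X,\R)$ is a finite union of rational complex subspaces. These subspaces belong to a finite list which depends only on $X$.
\end{imain}

Thus $\Sigma^k(X,R)$ is always symmetric, and it is either empty or dense and connected. Our next result identifies the invariants of degree at least $n$. It applies to aspherical K\"ahler manifolds and to their complex submanifolds.

\begin{imain}\label{thC}
Assume that $X$ has a K\"ahler class which vanishes on $\pi_2(X)$. For $\alpha\in W$ the following conditions are equivalent.
\begin{enumerate}
\item The form $\alpha$ has no zeros.
\item The class $[\re\alpha]$ is represented by a closed real one-form without zeros.
\item One has $\alpha\in\Sigma^k(X,R)$ for all $k$ and all $R$.
\item One has $\alpha\in\Sigma^n(X,\Q)$.
\end{enumerate}
\end{imain}

Kotschick~\cite{Kot} conjectured that a compact K\"ahler manifold fibers over the circle if and only if it has a holomorphic one-form without zeros. By Tischler's theorem, a closed manifold fibers over the circle exactly when it has a closed one-form without zeros. So Theorem~\ref{thC} proves the conjecture, class by class, for the manifolds it covers. For groups we obtain the following answer to the problem stated above.

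\begin{cor}\label{groups}
Assume that $X$ is aspherical.
\begin{enumerate}
\item For each $k$ and $R$ there are finitely many holomorphic maps $q_l:X\to T_l$ to complex tori with the following property. A subgroup $N\supset[G,G]$ is of type $\FP_k(R)$ if and only if $(q_l)_*(N)$ has finite index in $\pi_1(T_l)$ for every $l$.
\item Let $\chi:G\to\Z$ be surjective. Then $\ker\chi$ is of type $\FP_n(\Q)$ if and only if $\chi$ is induced by a smooth fibration of $X$ over the circle, if and only if the holomorphic one-form corresponding to $\chi$ has no zeros.
\item The set of holomorphic one-forms having a zero is a finite union of rational complex subspaces. As a subset of ${\rm Hom}(G,\R)$ it depends only on $G$.
\end{enumerate}
\end{cor}

Let us compare these statements with earlier work.

\medskip
\noindent$\bullet$ For a proper map to a disk, the splitting in Theorem~\ref{thA} is the classical decomposition into Lefschetz thimbles. The idea that critical points contribute without cancellation on an infinite cover is the one behind Theorem~\ref{np}. Simpson~\cite{Si1} initiated the study of the non-proper map $F$, whose critical values can be dense, and his work is the basis of~\cite{De,LP1}. A local-to-global isomorphism for the twisted cohomology of a holomorphic one-form appears in the work of Kontsevich and Soibelman~\cite{KS}.

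\noindent$\bullet$ Theorem~\ref{thB} extends to all degrees the linearity statement contained in Theorem~\ref{delzant}. For $k\ge2$, Papadima and Suciu~\cite{PS} and recently Liu and Suciu~\cite{LS} bounded $\Sigma^k$ from above in terms of homology jump loci. Such bounds use finite-dimensional coefficients and give necessary conditions for a class to lie in $\Sigma^k$. We do not use jump loci.

\noindent$\bullet$ Kotschick's conjecture was established for surfaces~\cite{Kot,Sch} and for projective threefolds~\cite{HS}. The case of a simple Albanese variety, and the linearity of the set of forms with zeros, are studied in~\cite{DHL}. Popa and Schnell~\cite{PoS} proved that every holomorphic one-form on a projective manifold of general type has a zero. With Theorem~\ref{thC}, this shows that an aspherical projective manifold of general type never fibers over the circle.

\noindent$\bullet$ The proof of Theorem~\ref{thC} twists differential forms on $\wX$ by a line bundle of small curvature. This device is due to Gromov~\cite{Gr}, and the passage from such twists to a flat Hilbert bundle is in the spirit of~\cite{HaS}. Our construction of sections is close to the nonvanishing theorems of Koll\'ar~\cite{Ko} and Takayama~\cite{Ta} for varieties with large fundamental group.

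\noindent$\bullet$ We only treat homological invariants. The homotopical invariant $\Sigma^2$, which governs finite presentability, is not determined here. If $X$ is not aspherical, Theorem~\ref{thB} is a statement about the manifold and not about the group $G$.

\subsection{Pencils on ball quotients}

The subgroups of hyperbolic groups built in~\cite{LP1,LP2} are not K\"ahler groups in general; see the discussion in~\cite[\S5.2]{LP2}. The K\"ahler groups of~\cite{DPS,NP} lie in direct products. To combine the two features one needs a negatively curved manifold of dimension at least $3$ to which Theorem~\ref{np} applies. In dimension $2$, the Cartwright--Steger surface used in~\cite{NP} is such a manifold. We provide examples in all dimensions.

\begin{imain}\label{thD}
For every $n\ge2$ there is a compact quotient of the unit ball of $\C^n$ with an irrational pencil over an elliptic curve, whose critical set is nonempty and consists of nondegenerate points. Hence, for $n\ge3$, some cocompact lattice of ${\rm PU}(n,1)$ has a normal subgroup which is the fundamental group of a smooth projective variety and is of type $\mathscr{F}_{n-1}$ but not of type $\FP_n(\Q)$.
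\end{imain}

Theorems~\ref{thA}, \ref{thB}, \ref{thC} and~\ref{thD} are proved in Sections~\ref{half}, \ref{lin}, \ref{zeros} and~\ref{ball} respectively.

\section{Homology of half-spaces}\label{half}

We fix a nonzero form $\alpha\in W$ and write $Z=Z(\alpha)$.

\subsection{Boxes}

A local primitive of $\alpha$ is locally constant on the analytic set $Z$. The local primitives which vanish on $Z$ therefore glue to a holomorphic function $f$ on a neighborhood $U$ of $Z$. Let $\rho:X\to[0,\infty)$ be a smooth function with zero set $Z$. By Sard's theorem there is an $r>0$ such that $\{\rho\le r\}\subset U$ and $r$ is a regular value of the restriction of $\rho$ to the manifold $f^{-1}(0)\setminus Z$. By compactness, for $\delta>0$ small enough,
\begin{equation}\label{transv}
(f,\rho):U\to\C\times\R\ \text{ is a submersion along }\ \{\rho=r,\ |f|\le4\delta\}.
\end{equation}
Let $Q$ be the open square $\{|\re z|<\delta,\ |\im z|<\delta\}$. The set
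$$O=\{\rho<r\}\cap f^{-1}(Q)$$
is a \emph{box of size $\delta$} for $\alpha$. Both $r$ and $\delta$ can be taken arbitrarily small. We use the same letter for a function or a vector field on $X$ and for its lift to $\wX$. The components $O_j$ of $p^{-1}(O)$ form a countable family, and $F=f+c_j$ on $O_j$. For $s\in(-\delta,\delta)$ we put $O_j^s=O_j\cap\{\re f<s\}$, so that $O_j^-=O_j^0$.

\begin{lem}\label{local}
If $s\le0$ and if $z\in Q$ satisfies $\re z<s$, the inclusions $O_j\cap f^{-1}(z)\subset O_j^s\subset O_j^-$ are homotopy equivalences. If $s>0$, then $H_*(O_j,O_j^s)=0$.
\end{lem}

\begin{proof}
The map $f:\{\rho\le r\}\cap f^{-1}(Q)\to Q$ is proper. It is a submersion outside $Z$, and so is its restriction to the boundary by~\eqref{transv}. By Ehresmann's theorem, $f:O_j\to Q$ is a locally trivial fibration over $Q\setminus\{0\}$. The first assertion follows, since the bases involved are convex and avoid $0$. If $s>0$, we can excise $f^{-1}(0)$ from the pair $(O_j,O_j^s)$. What remains is the preimage of the pair $(Q\setminus\{0\},\ Q\cap\{\re z<s\}\setminus\{0\})$, whose inclusion is a homotopy equivalence.
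\end{proof}

Using~\eqref{transv} and a partition of unity, choose a smooth real vector field $v$ on $X\setminus Z$ such that
\begin{equation}\label{field}
\alpha(v)=-1,\qquad d\rho(v)=0\ \text{ on }\{\rho=r,\ |f|\le2\delta\}.
\end{equation}
Along its trajectories $\im F$ is constant and $\re F$ decreases at unit speed. A trajectory can leave $O_j$ only at a point where $\re f=-\delta$. Let $\chi:X\to[0,1]$ be a smooth function which vanishes near $Z$ and is equal to $1$ outside $O\cap\{|f|<\delta/4\}$. Then $\chi v$ is a smooth vector field on $X$.

\subsection{Thin slabs}

We first compute the homology of a thin slab. The case $\Omega=\wX$ of the next proposition is enough for Theorem~\ref{thA}; the general case will be used in Section~\ref{lin}.

\begin{prop}\label{slab}
Let $a<b\le a+\delta/4$. Let $\Omega\subset\wX$ be an open set which contains every $O_j$ that it meets. Assume that no trajectory of $\chi v$ leaves $\Omega$ at a point where $\re F\ge a-\delta/4$. Then the inclusions induce an isomorphism
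$$\bigoplus H_*(O_j\cap X^b,O_j\cap X^a)\longrightarrow H_*(\Omega\cap X^b,\Omega\cap X^a),$$
where the sum is over those $j$ such that $O_j\subset\Omega$ and $a\le\re c_j<b$. Each term of the sum is isomorphic to $H_*(O_j,O_j^-)$.
\end{prop}

\begin{proof}
Let $\kappa:\R\to[0,1]$ be smooth, equal to $1$ on $[a,\infty)$ and to $0$ on $(-\infty,a-\delta/4]$. Let $(\phi_t)_{t\ge0}$ be the flow of $\kappa(\re F)\chi v$. It preserves $\Omega$, $X^a$ and $X^b$. Let $J$ be the set of indices $j$ such that $O_j\subset\Omega$ and $a-\delta/4\le\re c_j\le b+\delta/4$. For $j\in J$ the flow preserves $O_j$, because $\re F\le a-\delta/2$ on the face $\{\re f=-\delta\}$. Hence it preserves the open set
$$Y=(\Omega\cap X^a)\cup\bigcup_{j\in J}(O_j\cap X^b).$$

A point with $\chi<1$ lies in some $O_j$ and satisfies $|F-c_j|<\delta/4$. If it also lies in $\Omega$ and satisfies $a\le\re F<b$, then $j\in J$ and the point is in $Y$. So $\re F$ decreases at unit speed on $(\Omega\cap X^b)\setminus Y$, and $\phi_{\delta/4}$ maps $\Omega\cap X^b$ into $Y$. It follows that the inclusion of $(Y,\Omega\cap X^a)$ in $(\Omega\cap X^b,\Omega\cap X^a)$ is a homotopy equivalence of pairs. By excision for open sets,
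$$H_*(\Omega\cap X^b,\Omega\cap X^a)\simeq\bigoplus_{j\in J}H_*(O_j^{s'},O_j^{s}),\qquad s=a-\re c_j,\quad s'=b-\re c_j.$$
Here $s$ and $s'$ lie in $[-\delta/2,\delta/2]$. By Lemma~\ref{local}, the term of index $j$ is isomorphic to $H_*(O_j,O_j^-)$ if $s\le0<s'$, and is zero otherwise.
\end{proof}

The next two statements use that $F$ is complex valued. A vanishing cycle lies in a single fiber of $F$, and a generic fiber can be moved to the left without ever meeting a critical point.

\begin{lem}\label{ray}
Let $\ell=\{c-t:t\ge0\}\subset\C$ be a ray containing none of the $c_j$. Then the flow of $v$ is defined on $F^{-1}(\ell)$ for all positive times. Consequently, if $\ell'\subset\ell$ is a subray, the inclusion $F^{-1}(\ell')\subset F^{-1}(\ell)$ is a homotopy equivalence.
\end{lem}

\begin{proof}
The set $F^{-1}(\ell)$ does not meet $p^{-1}(Z)$. Suppose that a trajectory $x(t)$ in it has a finite lifetime $t_0$. Then $p(x(t))$ accumulates on $Z$ as $t\to t_0$. Choose a neighborhood $O'$ of $Z$ whose closure is contained in $O$. The field $v$ is bounded outside $O'$, so a trajectory needs a definite amount of time to go from $O'$ to the complement of $O$. Therefore $x(t)$ stays in a single $O_j$ for $t$ close to $t_0$. There $F=f+c_j$, and $f(x(t))$ accumulates at $0$. Hence $c_j\in\ell$, a contradiction.
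\end{proof}

\begin{prop}\label{split}
If $a'<a<b\le a+\delta/4$, the following sequence is split exact for all $i$:
$$0\to H_i(X^a,X^{a'})\to H_i(X^b,X^{a'})\to H_i(X^b,X^a)\to0.$$
\end{prop}

\begin{proof}
By the exact sequence of the triple, it suffices to construct a section of the last map in all degrees. We do so on each summand given by Proposition~\ref{slab}. Let $j$ be such that $a\le\re c_j<b$. Choose $c\in c_j+Q$ with $\re c<a$, whose imaginary part differs from that of every $c_l$. This is possible since there are countably many $c_l$. The ray $\ell$ starting at $c$ satisfies the hypothesis of Lemma~\ref{ray}. Let $\ell'\subset\ell$ be a subray on which $\re z<a'$, and let $M=O_j\cap F^{-1}(c)$. Consider the maps induced by inclusions
$$H_i(O_j\cap X^b,M)\to H_i(X^b,F^{-1}(\ell))\xleftarrow{\ \simeq\ }H_i(X^b,F^{-1}(\ell'))\to H_i(X^b,X^{a'}).$$
All of them commute with the natural maps to $H_i(X^b,X^a)$, because $F^{-1}(\ell)\subset X^a$. By Lemma~\ref{local}, the first group maps isomorphically onto the summand of index $j$. This gives the section.
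\end{proof}

\begin{proof}[Proof of Theorem~\ref{thA}]
Put $a_m=a+m\delta/4$. By Propositions~\ref{slab} and~\ref{split}, $H_i(X^{a_{m+1}},X^a)$ is the direct sum of $H_i(X^{a_m},X^a)$ and of the groups $H_i(O_j,O_j^-)$ with $a_m\le\re c_j<a_{m+1}$. Taking the direct limit over $m$ gives the first assertion. It follows that $V_i(\alpha)=0$ if and only if $H_i(\wX,X^a)=0$ for all $a$. If this holds for all $i\le k$, then clearly $\alpha\in\Sigma^k(X,R)$.

For the converse, Proposition~\ref{split} and a direct limit show that $H_{i-1}(X^{a+\lambda},X^{a})$ injects into $H_{i-1}(\wX,X^{a})$ for all $a$ and all $\lambda\ge0$. By the exact sequence of the triple, the map~\eqref{defsigma} is always surjective. If it is zero for all $a$, then $H_i(\wX,X^a)=0$ for all $a$.
\end{proof}

\section{Linearity of the invariants}\label{lin}

We begin with a standard criterion from~\cite{BR,FGS}, and recall its proof. Fix a smooth triangulation of $X$ and let $C_*$ be the simplicial chain complex of $\wX$ over $R$. The \emph{height} $h(\sigma)$ of a simplex $\sigma$ of $\wX$ is the value of $\re F$ at its barycenter.

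\begin{lem}\label{crit}
One has $\alpha\in\Sigma^k(X,R)$ if and only if there are $RG$-linear maps $P:C_i\to C_{i+1}$, $0\le i\le k$, such that $A=1-\partial P-P\partial$ sends every simplex of dimension at most $k$ to a combination of simplices of strictly smaller height. In particular $\Sigma^k(X,R)$ is open.
\end{lem}

\begin{proof}
The oscillation of $\re F$ on simplices is bounded. So in~\eqref{defsigma} we may replace $X^a$ by the largest subcomplex that it contains, at the cost of changing $\lambda$.

Assume that $\alpha\in\Sigma^k(X,R)$, and let $\mu$ be large compared with $\lambda$ and with this oscillation. We define $P$ on orbit representatives, by induction on $i$, so that $A$ lowers the height of $i$-simplices by at least $(k+1-i)\mu$. If $\sigma$ is an $i$-simplex, the boundary of $\sigma-P\partial\sigma$ is $A\partial\sigma$, which has been lowered by $(k+2-i)\mu$. By~\eqref{defsigma}, $\sigma-P\partial\sigma$ is the sum of a boundary $\partial P\sigma$ and of a chain of height at most $h(\sigma)-(k+1-i)\mu$.

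Conversely, for a chain $z$ of degree at most $k$ and for $m\ge1$ we have
$$z=A^mz+\partial P\sum_{l<m}A^lz+P\sum_{l<m}A^l\partial z.$$
There are finitely many orbits of simplices. Hence $A$ lowers heights by a definite amount, and $P$ raises them by a bounded amount. Taking $m$ large shows that~\eqref{defsigma} is zero for some $\lambda$. Finally, for a given $P$ the criterion consists of finitely many strict linear inequalities on $\alpha$.
\end{proof}

For $\alpha\in W$, let $W_\alpha$ be the set of forms $\beta\in W$ whose local primitives are locally constant on $Z(\alpha)$. It is a complex subspace containing $\alpha$. As in Section~\ref{half}, each $\beta\in W_\alpha$ has a primitive near $Z(\alpha)$ which vanishes on $Z(\alpha)$. In particular its periods along loops in $Z(\alpha)$ are zero.

\begin{lem}\label{walpha}
The space $W_\alpha$ is the kernel of the restriction map $H^1(X,\R)\to H^1(Z(\alpha),\R)$. Hence it is rational. Only finitely many subspaces occur as $\alpha$ ranges over $W$.
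\end{lem}

\begin{proof}
We just saw that $W_\alpha$ is contained in the kernel. Let $\beta$ be in the kernel. The local primitives of $\re\beta$ can then be adjusted by constants so that they glue to a continuous function on $Z(\alpha)$. This function is locally the real part of a holomorphic function. Since $Z(\alpha)$ is a compact analytic set, the maximum principle shows that it is locally constant. The holomorphic local primitives of $\beta$ are then locally constant on $Z(\alpha)$, by the open mapping theorem.

The projection $\{(x,[\alpha])\in X\times\mathbb{P}(W):\alpha(x)=0\}\to\mathbb{P}(W)$ is a holomorphic map between compact analytic spaces. By the Thom--Mather theory~\cite[Part I, Chapter 1]{GM}, $\mathbb{P}(W)$ is a finite union of connected strata over each of which it is a locally trivial topological fibration. The image of $H_1(Z(\alpha),\Z)$ in $H_1(X,\Z)$ is constant on each stratum, and so is $W_\alpha$.
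\end{proof}

The key point is that vanishing homology survives small deformations in the directions of $W_\alpha$.

\begin{prop}\label{stable}
Let $\alpha\ne0$ be outside $\Sigma^k(X,R)$. Then $\alpha+\beta\notin\Sigma^k(X,R)$ for all sufficiently small $\beta\in W_\alpha$.
\end{prop}

\begin{proof}
Choose a neighborhood $U$ of $Z(\alpha)$ on which every $\beta\in W_\alpha$ has a primitive $g_\beta$ vanishing on $Z(\alpha)$ and depending linearly on $\beta$. Choose $\rho$, $r$, $\delta$ defining a box for $\alpha$, with $\{\rho\le r\}\subset U$. For $s\in[0,1]$ put $f_s=f+sg_\beta$ and
$$O(s)=\{\rho<r\}\cap f_s^{-1}(Q).$$
If $\beta$ is small enough, the following holds for all $s$. The zeros of $\alpha+s\beta$ lie in $\{\rho<r,\ |f_s|<\delta/4\}$, and $(f_s,\rho)$ is a submersion along $\{\rho=r,\ |f_s|\le3\delta\}$. The closures of the sets $O(s)$ then form a smooth family of compact manifolds with corners, transverse to the hypersurfaces $\{\re f_s=-\delta/2\}$. By Ehresmann's theorem the pairs
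$$\big(O(s),\ O(s)\cap\{\re f_s<-\delta/2\}\big)$$
are isotopic in $X$. Hence their preimages in $\wX$ have the same homology. For $s=0$ this homology is $V_*(\alpha)$, by Lemma~\ref{local}.

Suppose that $\alpha'=\alpha+\beta$ lies in $\Sigma^k(X,R)$. Choose a box $O'$ for $\alpha'$, of size $\delta'\le\delta$, whose defining set $\{\rho'\le r'\}$ is contained in $O(1)$. By Theorem~\ref{thA}, the vanishing homology computed with $O'$ is zero up to degree $k$. Choose a vector field $v'$ as in~\eqref{field} for $\alpha'$ and $O'$, which satisfies in addition $d\rho(v')=0$ on $\{\rho=r,\ |f_1|\le2\delta\}$. This is possible because the two tangency conditions concern disjoint compact sets.

Let $\Omega$ be a component of $p^{-1}(O(1))$, and let $F'$ be the primitive of $p^*\alpha'$ which is equal to $f_1$ on $\Omega$. A trajectory of $v'$ can leave $\Omega$ only where $\re F'=-\delta$. So Proposition~\ref{slab}, for the form $\alpha'$, applies to $\Omega$ whenever $-\delta/2\le a<b\le a+\delta'/4$. Cutting $[-\delta/2,\delta]$ into finitely many such intervals, we get
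$$H_i\big(\Omega,\ \Omega\cap\{\re F'<-\delta/2\}\big)=0\qquad(i\le k).$$
This holds for every $\Omega$. By the first paragraph, $V_i(\alpha)=0$ for $i\le k$. Theorem~\ref{thA} gives $\alpha\in\Sigma^k(X,R)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thB}]
Let $\mathcal{B}$ be the complement of $\Sigma^k(X,R)$. It is closed by Lemma~\ref{crit}. By Lemma~\ref{walpha} it suffices to show that $W_\alpha\subset\mathcal{B}$ for each $\alpha\in\mathcal{B}$. Since $W_0=\{0\}$, we can assume that $\alpha\neq0$. Consider the set
$$S=\{\beta\in W_\alpha: W_\alpha\subset W_\beta\}.$$
It contains $\alpha$ and does not contain $0$.

Let $\beta\in W_\alpha\setminus S$. By Lemma~\ref{walpha} there is a loop $\gamma$ in $Z(\beta)$ along which some element of $W_\alpha$ has a nonzero period. On the other hand $\int_\gamma\beta=0$. So $\beta$ lies in a complex hyperplane of $W_\alpha$ determined by the class of $\gamma$ in $H_1(X,\Z)$. Hence $S$ contains the complement of countably many complex hyperplanes of $W_\alpha$. Such a complement is dense. It is also connected, since the complex line through two of its points meets each hyperplane at most once. Therefore $S$ is dense in $W_\alpha$ and connected.

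The set $S\cap\mathcal{B}$ is nonempty and closed in $S$. It is open in $S$ by Proposition~\ref{stable}, because $W_\alpha\subset W_\beta$ for $\beta\in S$. Thus $S\subset\mathcal{B}$, and taking closures gives $W_\alpha\subset\mathcal{B}$.
\end{proof}

\section{Zeros of one-forms on aspherical manifolds}\label{zeros}

We now prove Theorem~\ref{thC}. Let $\omega$ be a K\"ahler form whose class vanishes on $\pi_2(X)$. By the Hurewicz theorem its lift to $\wX$ is exact, and we write $\omega=d\eta$ with $\eta$ real. We make no assumption on the growth of $\eta$.

For $\eps\ge0$, let $L^\eps$ be the trivial Hermitian line bundle on $\wX$ with the connection $d-i\eps\eta$. The $(0,1)$-part $\dbar_\eps$ of this connection makes it a holomorphic line bundle with curvature form $\eps\omega$. For $\gamma\in G$, write $\gamma^*\eta-\eta=d\varphi_\gamma$ with $\varphi_\gamma$ real, and define
$$M_\gamma u=e^{-i\eps\varphi_\gamma}\gamma^*u$$
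for $L^\eps$-valued forms $u$. These operators are unitary on $L^2$ forms and commute with the connection. There are real constants $c(\gamma,\gamma')$ such that
\begin{equation}\label{cocycle}
M_{\gamma'}M_\gamma=e^{i\eps c(\gamma,\gamma')}M_{\gamma\gamma'}.
\end{equation}

We will show that the $L^2$ holomorphic $n$-forms with values in $L^\eps$ have no common zero. We will then show that, if $\alpha\in\Sigma^n(X,\Q)$ and $\eps$ is small, they all vanish at the zeros of $\alpha$.

\subsection{Sections of the twisted canonical bundle}

\begin{prop}\label{sections}
For every $\eps>0$ and every $x\in\wX$, there is a square integrable holomorphic section of $K_{\wX}\otimes L^\eps$ which does not vanish at $x$.
\end{prop}

\begin{proof}
We first recall a classical criterion. It is enough to find a function $\psi$ on $\wX$ such that:
\begin{enumerate}
\item[(a)] $\psi$ is bounded above, and is a decreasing limit of smooth functions $\psi_\nu$ satisfying $i\partial\dbar\psi_\nu\ge-\frac{\eps}{2}\omega$;
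\item[(b)] $\psi$ is locally bounded on a punctured neighborhood of $x$, and $e^{-\psi}$ is not integrable near $x$.
\end{enumerate}
Indeed, let $s_0$ be a smooth section supported in that neighborhood, holomorphic near $x$ and nonzero at $x$. The $L^2$ estimates on the complete K\"ahler manifold $\wX$~\cite{Dem} give sections $w_\nu$ with $\dbar_\eps w_\nu=\dbar_\eps s_0$ and
$$\int|w_\nu|^2e^{-\psi_\nu}\le\frac{2}{\eps}\int|\dbar_\eps s_0|^2e^{-\psi}<\infty.$$
A weak limit $w$ satisfies $\dbar_\eps w=\dbar_\eps s_0$ and $\int|w|^2e^{-\psi}<\infty$. It is square integrable by (a) and vanishes at $x$ by (b). Then $s_0-w$ is the required section.

Take first for $\psi$ the product of $n\log|z-x|^2$ with a cutoff function, in local coordinates $z$. By cocompactness, this works simultaneously for all $x$ when $\eps$ is equal to a large enough number $m$. Let $\mathcal{H}$ be the Hilbert space of $L^2$ holomorphic sections of $K_{\wX}\otimes L^m$. Let $B(y)=\sum_l|s_l(y)|^2$, where $(s_l)$ is an orthonormal basis of $\mathcal{H}$. This function is smooth and positive. It is $G$-invariant thanks to the operators $M_\gamma$, so it is bounded above and below by positive constants.

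Fix $x$ and an integer $N$. Let $\mathcal{H}_N\subset\mathcal{H}$ be the subspace of sections vanishing to order at least $N$ at $x$, and let $B_N$ be the analogous function for $\mathcal{H}_N$. Since $\mathcal{H}_N$ has finite codimension, $B-B_N$ is a finite sum of functions $|s|^2$ with $s\in\mathcal{H}$. Each of them tends to $0$ at infinity, by the mean value inequality, which is uniform on $\wX$ thanks to the $M_\gamma$. Hence the zero set of $B_N$ is a compact analytic subset of $\wX$. As $\omega$ is exact, Stokes' theorem shows that this set is finite.

Let $C>0$ be such that the curvature form of $K_{\wX}\otimes L^m$ is at most $C\omega$. For $\eps>0$ arbitrary, put $\theta=\eps/(2C)$ and
$$\psi=\theta\log B_N,\qquad\psi_\nu=\theta\log(B_N+B/\nu).$$
The function $B_N+B/\nu$ is a sum of squared norms of holomorphic sections, so (a) holds. We have $B_N=O(|z-x|^{2N})$ near $x$, and $x$ is an isolated zero of $B_N$. So (b) holds as soon as $N\theta\ge n$.
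\end{proof}

\subsection{A spectral gap}

In this subsection we assume that $\alpha\in\Sigma^n(X,\Q)$, and we write $\xi=[\re\alpha]\in{\rm Hom}(G,\R)$. If $\pi$ is a unitary representation of $G$ on a Hilbert space, a form $U$ on $\wX$ with values in that space is \emph{equivariant} if $\gamma^*U=\pi(\gamma)U$ for all $\gamma\in G$. For $t>0$ consider the operator
$$D=d+2t\re\alpha\wedge\cdot\,.$$

\begin{lem}\label{exact}
There is a $t>0$ such that, for every unitary representation $\pi$, every smooth equivariant $n$-form $U$ with $DU=0$ can be written as $DU'$, with $U'$ smooth and equivariant.
\end{lem}

\begin{proof}
Multiplication by $e^{2t\re F}$ conjugates $D$ to $d$. The Poincar\'e lemma holds for forms with values in a Hilbert space. So the de Rham theorem identifies the cohomology of $D$ with that of the simplicial cochains $c$ on $\wX$ which satisfy $c(\gamma\sigma)=e^{2t\xi(\gamma)}\pi(\gamma)c(\sigma)$. In each degree these cochains form a Banach space for the norm $\max_\sigma e^{-2th(\sigma)}|c(\sigma)|$.

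Let $P$ and $A$ be given by Lemma~\ref{crit} for $k=n$ and $R=\Q$. The map $A$ lowers heights by at least some $\mu>0$. In degrees at most $n$, the operator $c\mapsto c\circ A$ therefore has norm at most $Ce^{-2t\mu}$, where $C$ is independent of $t$ and $\pi$. Choose $t$ so that this is less than $1$. If $c$ is an $n$-cocycle, then $c-c\circ A=c\circ P\circ\partial$. Since $A$ commutes with $\partial$, we get
$$c=\Big(\sum_{l\ge0}c\circ P\circ A^l\Big)\circ\partial.\qedhere$$
\end{proof}

We fix this value of $t$. On $L^\eps$-valued forms, graded by total degree, consider
$$D''_\eps=\dbar_\eps+t\alpha\wedge\cdot\,,\qquad\square_\eps=D''_\eps(D''_\eps)^*+(D''_\eps)^*D''_\eps.$$
We have $(D''_\eps)^2=0$ because $\alpha$ is holomorphic. We give $D''_\eps$ its maximal domain in $L^2$, so that $\square_\eps$ is self-adjoint and nonnegative. As a differential operator, $\square_\eps$ is elliptic, commutes with the $M_\gamma$, and has coefficients which are polynomial in $\eps$. For $\eps=0$, the K\"ahler identities for the Higgs bundle $(\mathcal{O},t\alpha)$~\cite[\S2]{Si2} give the equality of differential operators
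\begin{equation}\label{kahler}
DD^*+D^*D=2\,\square_0.
\end{equation}

\begin{prop}\label{gap}
For $\eps>0$ small enough, $\square_\eps$ has a bounded inverse on $L^2$ forms of degree $n$.
\end{prop}

\begin{proof}
Suppose not. Then there are $\eps_j\to0$ and $n$-forms $u_j$ of norm $1$, such that $u_j$ lies in the spectral subspace of $\square_{\eps_j}$ for the interval $[0,1/j]$. Thus $\|\square_{\eps_j}^mu_j\|\le j^{-m}$ for all $m\ge0$. Consider the form
$$U_j=(M_\gamma u_j)_{\gamma\in G}$$
on $\wX$, with values in $\ell^2(G)$. The integral of $|U_j|^2$ over a fundamental domain is $1$. For each compact set $K\subset\wX$ there is a constant $C_K$ such that
$$\int_K|\square_{\eps_j}^mU_j|^2=\sum_{\gamma\in G}\int_{\gamma K}|\square_{\eps_j}^mu_j|^2\le C_K\,j^{-2m}.$$
The coefficients of $\square_{\eps_j}$ converge smoothly on compact sets to those of $\square_0$. We apply the interior elliptic estimates and the Sobolev inequality to each component of $U_j$, and we sum their squares. This shows that all derivatives of $U_j$ are locally bounded, uniformly in $j$. The same argument shows that $\square_{\eps_j}U_j\to0$ locally uniformly.

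Fix a nonprincipal ultrafilter. The sequence $(U_j)$ defines pointwise a form $U$ with values in the ultrapower of $\ell^2(G)$, which is a Hilbert space. By the uniform bounds and Taylor's formula, $U$ is smooth and its derivatives are the ultralimits of those of the $U_j$. Hence $\square_0U=0$. By equicontinuity, the integral of $|U|^2$ over a fundamental domain is $1$.

Let $\gamma'\in G$. By~\eqref{cocycle}, $M_{\gamma'}U_j=\pi_j(\gamma')U_j$, where $\pi_j(\gamma')$ is a unitary operator of $\ell^2(G)$ which permutes the coordinates and multiplies them by phases. The functions $e^{-i\eps_j\varphi_{\gamma'}}$ tend to $1$ locally uniformly. In the limit we obtain $\gamma'^*U=\pi(\gamma')U$ for a unitary operator $\pi(\gamma')$ of the ultrapower. This identity shows that the operators $\pi(\gamma')$ preserve the closed span of the values of $U$, and that they define a representation of $G$ on it.

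Thus $U$ is a form on the compact manifold $X$ with values in a flat Hilbert bundle. By~\eqref{kahler} and integration by parts, $DU=0$ and $D^*U=0$. By Lemma~\ref{exact} we can write $U=DU'$. Then $\|U\|^2=\langle D^*U,U'\rangle=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thC}]
The forms $\alpha$ and $\re\alpha$ have the same zeros, so (1) implies (2). Assume (2), and let $h'$ be a primitive on $\wX$ of a closed form without zeros in the class $[\re\alpha]$. A normalized gradient flow identifies $\wX$ with $\{h'=0\}\times\R$, so $H_*(\wX,\{h'<a\})=0$ for all $a$. Since $h'-\re F$ is bounded, (3) follows. Clearly (3) implies (4).

Assume (4), and let $\eps>0$ be as in Proposition~\ref{gap}. Let $s$ be a square integrable holomorphic section of $K_{\wX}\otimes L^\eps$. It is an $(n,0)$-form, so $\alpha\wedge s=0$ and $D''_\eps s=0$. The form $u=\square_\eps^{-1}s$ is smooth by elliptic regularity. The form
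$$(D''_\eps)^*D''_\eps u=s-D''_\eps(D''_\eps)^*u$$
lies both in the kernel of $D''_\eps$ and in its orthogonal complement, hence is zero. So $s=D''_\eps y$ for the smooth $(n-1)$-form $y=(D''_\eps)^*u$. Taking components of type $(n,0)$, we find
$$s=t\,\alpha\wedge y^{n-1,0}.$$
Therefore $s$ vanishes on $p^{-1}(Z(\alpha))$. By Proposition~\ref{sections}, this set is empty.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{groups}]
Write the subspaces given by Theorem~\ref{thB} as $q_l^*H^1(T_l,\R)$, where $T_l$ is a quotient of the Albanese torus. Such a subspace contains a nonzero character vanishing on $N$ if and only if $(q_l)_*(N)$ has infinite index. So the first item follows from~\eqref{br}.

If $\ker\chi$ is of type $\FP_n(\Q)$, then $\chi\in\Sigma^n(X,\Q)$ by~\eqref{br}, and the corresponding form $\alpha$ has no zeros by Theorem~\ref{thC}. If $\alpha$ has no zeros, integrating $\re\alpha$ gives a submersion $X\to\R/\Z$ inducing $\chi$. If $\chi$ is induced by a fibration, its kernel is the fundamental group of the fiber, which is a closed aspherical manifold. This proves the second item.

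Finally, the set of forms having a zero is the complement of $\Sigma^n(X,\Q)$ by Theorem~\ref{thC}. The third item then follows from Theorem~\ref{thB}.
\end{proof}

\section{Examples built from ball quotients}\label{ball}

Let $n\ge2$ and let $\mathbb{B}$ be the unit ball of $\C^n$. Let $E$ be a CM field whose maximal totally real subfield $E_0$ is different from $\Q$. Consider a Hermitian form on $E^{n+1}$ which has signature $(n,1)$ at one real place of $E_0$ and is definite at the others. Let $\mathcal{G}$ be the group of $E_0$-points of its unitary group. The image of $\mathcal{G}$ in ${\rm PU}(n,1)$ is dense. The congruence subgroups of $\mathcal{G}$ act properly and cocompactly on $\mathbb{B}$, and $\mathcal{G}$ commensurates them.

We use one result on the Albanese varieties of these quotients. It goes back to Shimura~\cite{Sh}, and in the form below it is contained in Liu's computation~\cite[Theorem 1.1]{Liu} of the homomorphisms from these Albanese varieties to abelian varieties with complex multiplication.

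\begin{thm}\label{liu}
Let $\Phi$ be a CM type of $E$. There is a torsion-free congruence subgroup $\Gamma_1<\mathcal{G}$ such that $\Gamma_1\backslash\mathbb{B}$ has a nonconstant holomorphic map to an abelian variety with complex multiplication, whose CM type is induced from the reflex type of $(E,\Phi)$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thD}]
Choose $E$ containing an imaginary quadratic field $K$, and let $\Phi$ be the set of embeddings of $E$ which extend a given embedding of $K$. The reflex field of $(E,\Phi)$ is $K$. So the abelian variety in Theorem~\ref{liu} is isogenous to a power of an elliptic curve $C$, and we get a nonconstant holomorphic map $\Gamma_1\backslash\mathbb{B}\to C$. We lift it to a holomorphic function $u:\mathbb{B}\to\C$.

We next follow an argument of Eyssidieux~\cite{Ey}, also used in~\cite{LP1}. At each point of $\mathbb{B}$ the differentials of the functions $u\circ g$, $g\in\mathcal{G}$, span the cotangent space. Otherwise, by density, $du$ would vanish on the ${\rm PU}(n,1)$-orbit of a unit tangent vector. This orbit is the whole unit tangent bundle, so $u$ would be constant. By compactness, finitely many of the forms $d(u\circ g)$ span the cotangent space at all points of a fundamental domain of $\Gamma_1$. Each of them has a finite $\Gamma_1$-orbit, since $g$ commensurates $\Gamma_1$. The union of these orbits is a finite family which spans the cotangent space everywhere.

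Hence there are a finite index subgroup $\Gamma<\Gamma_1$ and holomorphic maps $f_1,\dots,f_m$ from $X=\Gamma\backslash\mathbb{B}$ to $C$, whose differentials $\alpha_1,\dots,\alpha_m$ span the cotangent bundle of $X$. The set
$$\Big\{(x,a)\in X\times\C^m:\sum a_l\alpha_l(x)=0\Big\}$$
is then a manifold of dimension $m$, and its projection to $\C^m$ is proper. A point $a$ is a regular value of this projection exactly when all zeros of $\sum a_l\alpha_l$ are nondegenerate. By the theorems of Remmert and Sard, the critical values form an analytic cone different from $\C^m$. This cone is algebraic by Chow's theorem, so it does not contain $\Z^m$.

Choose $a\in\Z^m$ outside it, and use the group law of $C$ to define $f=\sum a_lf_l:X\to C$. The critical points of $f$ are nondegenerate. Their number is $(-1)^n$ times the Euler characteristic of $X$, which is positive by Hirzebruch's proportionality principle. Let $X\to S\to C$ be the Stein factorization of $f$. A ramification point of $S\to C$ would give a divisor of critical points of $f$, which is impossible since $n\ge2$. So $S$ is an elliptic curve and $X\to S$ is the required pencil. The last assertion of Theorem~\ref{thD} follows from Theorem~\ref{np}.
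\end{proof}

\begin{rem}
The lattice $\Gamma$ is Gromov hyperbolic. So for $n\ge3$ the fundamental group of a smooth fiber of this pencil is a projective group which is linear, contains no copy of $\Z^2$, and is not commensurable to any group with a finite classifying space. The construction applies to every Hermitian form as above, provided that $E$ contains an imaginary quadratic field.
\end{rem}

\end{document}
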